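# A sharp criterion for a Gaussian traveling wave in a population of fixed size

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a Moran model with $N$ individuals, each of which acquires mutations of effect $s_N$ at rate $\mu_N$, where $\mu_Ns_N^2\le1$. We show that the equilibrium distribution of fitness is asymptotically Gaussian if and only if $\log(N^3\mu_Ns_N^2)/\log^2(2+s_N/\mu_N)\to\infty$. Sufficiency is deduced from a limit theorem that allows a general, $N$-dependent distribution of beneficial and deleterious effects, and that also identifies the variance and the speed of the wave. This answers a question of Roberts and Schweinsberg and determines exactly when the Gaussian traveling wave of the biology literature occurs.

## 1 Introduction

In a large asexual population, many mutations compete at the same time. Since the work of Tsimring, Levine, and Kessler [19], the distribution of fitness in such a population has been described as a traveling wave. The wave is usually taken to be Gaussian, and much of the theory of rapid adaptation rests on this picture [4, 6, 13, 14, 17]. The picture fails when selection is too weak or mutations are too rare, so one would like to know for which parameters it is correct.

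The rigorous results for populations of fixed size either concern the speed alone or treat regimes in which the wave is not Gaussian. For a fixed mutation rate $\mu$ and a fixed effect $s$, Yu, Etheridge, and Cuthbertson [20] and Kelly [10, 11] bounded the speed. Durrett and Mayberry [5] and Schweinsberg [18] described the wave in detail for small $\mu$, when one fitness class usually contains almost the whole population. The case of faster mutation was posed as an open question in [18].

Roberts and Schweinsberg [16] obtained a Gaussian wave for a branching Brownian motion, in which individuals do not interact and the population size varies. Liu and Schweinsberg [12] refined their result. It was predicted in [16] that the discrete model with fixed size $N$ has a Gaussian wave if mutations are frequent and small enough for a Brownian approximation and $N^3\mu s^2\to\infty$. The authors of [16] pointed out that a Gaussian limit was not known in the discrete model for any parameters, and that the feedback between the fittest individuals and the bulk is a major obstacle.

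Here we prove this prediction as part of a necessary and sufficient condition. The Gaussian regime turns out to extend well beyond the range of the Brownian approximation.

### 1.1 The Model

There are $N$ individuals, with fitnesses $X_1(t),\dots,X_N(t)\in\mathbb R$. Let $\nu_N$ be a finite nonzero measure on $\mathbb R\setminus\{0\}$ with a finite second moment. There are three kinds of events.

* *Mutation.* Each individual has its fitness changed by $y$ at rate $\nu_N(dy)$.
* *Resampling.* For each ordered pair $(i,j)$, a copy of $i$ replaces $j$ at rate $1/N$.
* *Selection.* For each ordered pair $(i,j)$, a copy of $i$ replaces $j$ at rate $(X_i-X_j)_+/N$.

When $\nu_N$ is supported on $\{-s,s\}$, this is the model of [10, 11, 20]. The variant described in [16, 18] is treated in Section 1.5.

Let $m_t$ and $V_t$ be the empirical mean and variance of the fitnesses. The centered process $(X_i(t)-m_t)_{i\le N}$ has a unique stationary law (see Section 2.1), which we call *equilibrium*. In equilibrium, the mean fitness increases at the average rate $\mathbb E[V_0]+\int y\,\nu_N(dy)$.

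### 1.2 Main Results

Limits are taken as $N\to\infty$. We write $a\ll b$ if $a/b\to0$, $a\sim b$ if $a/b\to1$, $a\lesssim b$ if $a/b$ is bounded above, and $a\asymp b$ if $a\lesssim b\lesssim a$. For $d>0$, let
$$\zeta^{d}(t)=\frac1N\sum_{i=1}^N\delta_{(X_i(t)-m_t)/d}.$$
We say that the wave is *asymptotically Gaussian* if there are constants $d_N>0$ such that, in equilibrium, $\zeta^{d_N}(0)$ converges weakly in probability to the standard normal distribution.

**Theorem 1.1.** *Fix a bounded integer-valued random variable $\xi$ with $\mathbb P(\xi>0)>0$. Suppose that each individual mutates at rate $\mu_N>0$, with effects distributed as $s_N\xi$, where $s_N>0$ and $\mu_Ns_N^2\le1$. Then the wave is asymptotically Gaussian if and only if*
$$\lim_{N\to\infty}\frac{\log(N^3\mu_Ns_N^2)}{\log^2(2+s_N/\mu_N)}=\infty.\tag{1.1}$$

For example, if $\mu_N=N^{-a}$ and $s_N=N^{-b}$ with $a,b\ge0$, then the wave is asymptotically Gaussian exactly when $a\le b$ and $a+2b<3$.

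Sufficiency follows from a result for general $\nu_N$. From now on we usually omit the subscript $N$. Let
$$\psi(\theta)=\int(e^{\theta y}-1-\theta y)\,\nu(dy).$$
Given $T=T_N\in(0,\infty)$ with $\psi''(T)<\infty$, define $\sigma>0$ and $\Lambda$ by
$$\sigma^2=\psi'(T),\qquad \Lambda=\int_0^T\theta\big(\sigma^2-\psi'(\theta)\big)\,d\theta=\frac12\int_0^T\theta^2\psi''(\theta)\,d\theta.\tag{1.2}$$
We assume that $T$ can be chosen so that
$$\Lambda\sim\log\big(N\min\{\sigma,1\}\big)\tag{1.3}$$
and
$$\psi''(0)+\psi''(T)\ll\sigma^3.\tag{1.4}$$
Relation (1.3) is an equation for $T$. Condition (1.4) plays the role of Lyapunov's condition in the central limit theorem.

**Theorem 1.2.** *Assume (1.3) and (1.4). Suppose that either*

* *the population is in equilibrium and $\tau=0$, or*
* *all individuals have the same fitness at time zero, and $\tau$ is an independent uniform time in $[0,t_N]$, where $t_N\gg T$.*

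*Then $\zeta^\sigma(\tau)$ converges weakly in probability to the standard normal distribution, and $V_\tau/\sigma^2\to1$ in $L^1$. Moreover, for every $b>0$,*
$$\frac1\sigma\sup_{0\le t\le b/\sigma}\Big|m_{\tau+t}-m_\tau-\Big(\sigma^2+\int y\,\nu(dy)\Big)t\Big|\to_p0.\tag{1.5}$$

In time $1/\sigma$, selection moves the wave by one standard deviation. Thus (1.5) says that the wave travels steadily on the scale of its own width.

We show in Section 6 that (1.1) implies (1.3) and (1.4) for every bounded $\xi$ with $\mathbb P(\xi>0)>0$, integer-valued or not, when $T$ is defined by $\Lambda=\frac13\log(N^3\mu s^2)$. For $\xi=1$, this gives one formula for the variance throughout the Gaussian regime:
$$\sigma^2=\mu s(e^u-1),\qquad\text{where}\quad\frac{\mu}{2s}\Big(e^u(u^2-2u+2)-2\Big)=\frac13\log(N^3\mu s^2).\tag{1.6}$$
We prove the necessity of (1.1) only for integer-valued $\xi$, and we do not identify the shape of the wave when (1.1) fails.

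### 1.3 A heuristic analysis based on generating functions

Let $K_t(\theta)$ be the cumulant generating function of the centered empirical distribution. If random fluctuations are ignored, then
$$\partial_tK=\partial_\theta K+\psi(\theta)-\theta V.$$
A stationary solution with variance $\sigma^2$ therefore satisfies $K''(\theta)=\sigma^2-\psi'(\theta)$. Because $K$ is convex, this approximation must fail beyond the point $T$ at which $\psi'(T)=\sigma^2$.

Weighting an individual of fitness $x$ by $e^{\theta x}$ picks out the ancestors of the population that will be alive $\theta$ time units later. The relative entropy of these weights is $\theta K'(\theta)-K(\theta)$, which equals $\Lambda$ at $\theta=T$. Hence there are effectively $Ne^{-\Lambda}$ such ancestors. Fluctuations matter when this number is about $\max\{1,1/\sigma\}$, to logarithmic accuracy, which gives (1.3). Condition (1.4) says that $K''$ varies little on intervals of length $1/\sigma$, and this leads to the Gaussian shape.

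The difficulty is to show that fluctuations really are negligible for $\theta$ almost as large as $T$. We do this by iteration. If the mean is known to move at a certain speed, then the fittest individuals must be well ahead of it. They then multiply quickly enough to suppress fluctuations over a certain range of $\theta$, and this implies a better lower bound on the speed. Because the divergence in (1.1) may be arbitrarily slow, the estimates cannot afford to lose even logarithmic factors.

### 1.4 Additional connections to previous work

Suppose $\xi=1$ and $1\ll\log(N^3\mu s^2)\ll\mu/s$. Then $sT\to0$. With $\beta=s\sqrt\mu$ and $\rho=\beta T$, we have $\sigma^2\sim\beta\rho$ and $\Lambda\sim\rho^3/6\beta$, while (1.4) becomes $\rho^3/\beta\to\infty$. To leading order, this is the correspondence proposed in [16]. The boundary case $N^3\mu s^2\asymp1$ is the limit studied by Good, Walczak, Neher, and Desai [8].

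When $\mu\ll s$, condition (1.1) becomes $\log(Ns)\gg\log^2(s/\mu)$, which is Fisher's high speed regime [6]. Formula (1.6) agrees to leading order with the prediction of Rouzine, Brunet, and Wilke [17]. For a general distribution of effects, relations such as (1.2) and (1.3) were derived nonrigorously in [6] and by Melissa, Good, Fisher, and Desai [13].

Several ingredients of the proof have precedents. The deterministic equation for $K$ is well known [1, 7]. Versions of it appear in the heuristics of [6, 20], and finite population corrections to cumulants are studied in [15]. We control the logarithm of a positive martingale through a sum of squared weights, as is done for directed polymers [2, 3]. The use of moments of order $1+\kappa$ is familiar from multiplicative cascades [9]. Estimates showing that the mean follows the fittest individuals, as in Lemma 3.2, are used in [10, 20].

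### 1.5 Implications for reproduction proportional to fitness

In the discrete model of [16, 18], mutations of effect $s$ occur at rate $\mu$ per individual. Deaths occur at rate one, and the parent of the replacement is chosen with probability proportional to $\max\{0,1+X_i-m\}$. Our results carry over under the weak selection condition $\sigma^2T\to0$, which corresponds to the assumption $\rho\to0$ in [16].

**Corollary 1.3.** *Consider this model, started with no mutations. Suppose $\mu s^2\le1$ and (1.1) holds. Define $\sigma$ and $T=u/s$ by (1.6), and suppose $T\ll t_N\ll\sigma^{-2}$. If $\tau$ is an independent uniform time in $[0,t_N]$, then the conclusions of Theorem 1.2 hold, with $V_\tau/\sigma^2\to1$ in probability.*

### 1.6 Index of notation

| Symbol | Meaning |
|---|---|
| $A_t$, $M_t$ | Selection part and martingale part of $m_t-m_0$. See (2.3). |
| $D(\theta)$ | Loss of drift in $\log Y(\theta)$ caused by fluctuations. See (2.4). |
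| $K(\theta)$ | Cumulant generating function of the centered fitnesses. |
| $p_i(\theta)$ | Weight of individual $i$, proportional to $e^{\theta x_i}$. |
| $R(\theta)$, $S(\theta)$ | Relative entropy of the weights, and the sum of their squares. |
| $T$, $\sigma$, $\Lambda$ | Time scale, width and entropy of the wave. See (1.2). |
| $v$ | The expected variance $\mathbb E[V_0]$. |
| $Y(\theta)$ | Empirical mean of $e^{\theta x_i}$. |
| $\theta_\alpha$ | Solution of $\psi'(\theta_\alpha)=\alpha\sigma^2$. |

## 2 Outline of the Proofs

### 2.1 Conventions and the initial distribution

We subtract $t\int y\,\nu(dy)$ from all fitnesses, so that mutation has no drift. For the sake of Corollary 1.3, we prove Theorem 1.2 with resampling rates $\omega_{ij}/N$ in place of $1/N$. Here $\omega_{ij}=\omega_{ji}$ may depend on the centered configuration, and $|\omega_{ij}-1|\le\varepsilon$, where $\varepsilon=\varepsilon_N\le1/2$ tends to zero. We write $\mathcal L$ for the generator. For any function $\chi$, resampling and selection together give $\sum_i\chi(x_i)$ the drift $\sum_i(x_i-m)\chi(x_i)$.

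Let $\Delta=\max_ix_i-\min_ix_i$. This quantity increases only at mutations, and then by at most $|y|$, so the process does not explode. From any state, the following has probability at least some $\delta_N>0$: during one unit of time there is no mutation, and the only resampling events are ones in which a given individual of maximal fitness replaces each of the others. On this event $\Delta_1=0$. Therefore the centered process satisfies Doeblin's condition and has a unique stationary law. Also $\mathbb E[\Delta_1^2\mid X(0)]\le(1-\delta_N/2)\Delta_0^2+C_N$. Hence $\sup_t\mathbb E[\Delta_t^2]<\infty$, both in equilibrium and when $\Delta_0=0$.

In Sections 2 to 5, the state $X(0)$ is either in equilibrium, in which case we put $t_N=\infty$, or is the state reached from a constant configuration after an independent exponential time with mean $t_N\gg T$. The uniform density on $[0,t_N]$ is at most $e$ times this exponential density. It therefore suffices to prove the conclusions of Theorem 1.2 at time zero.

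We use two properties of this initial law. First, if $F$ is a nonnegative translation-invariant functional of the process and its events, then
$$\mathbb E[F(X(t+\cdot))]\le e^{t/t_N}\,\mathbb E[F(X)].\tag{2.1}$$
In particular, a time shift by $t\lesssim T$ changes probabilities by $o(1)$. Second, if $\varphi$ is translation-invariant and $0\le\varphi\le C\Delta$, then Dynkin's formula gives
$$\mathbb E[\mathcal L\varphi(X(0))]=\mathbb E[\varphi(X(0))]/t_N\ge0.\tag{2.2}$$
The formula applies because the absolute jumps of $\varphi$, weighted by their rates, sum to at most $C_N(1+\Delta^2)$.

Let $v=\mathbb E[V_0]$. Write $m_t-m_0=A_t+M_t$, where $A_t$ is the sum of the jumps of $m$ at selection events. Then $A$ is nondecreasing with compensator $\int_0^tV_u\,du$. The process $M$ is a martingale whose predictable quadratic variation grows at rate at most $(3V+\psi''(0))/N$. For $t\lesssim T$, we obtain
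$$\mathbb E[A_t]\le(1+o(1))vt,\qquad\mathbb E\Big[\sup_{u\le t}M_u^2\Big]\lesssim\frac{t\,(v+\psi''(0))}{N}.\tag{2.3}$$

### 2.2 Exponential weights

For a configuration $x$ and $\theta\ge0$, let
$$Y(\theta)=\frac1N\sum_ie^{\theta x_i},\qquad K(\theta)=\log Y(\theta)-\theta m,\qquad p_i(\theta)=\frac{e^{\theta x_i}}{NY(\theta)},\qquad S(\theta)=\sum_ip_i^2.$$
Primes on these functions denote derivatives in $\theta$, and a subscript $t$ denotes evaluation at $X(t)$. The function $K$ is convex, with $K(0)=K'(0)=0$.

Every event removes an individual of some fitness $x^-$ and inserts one of some fitness $x^+$. Using the configuration before the event, set
$$p^\pm=\frac{e^{\theta x^\pm}}{NY(\theta)},\qquad a=p^+-p^-,\qquad\hat p=\max\{p^+,p^-\}.$$
The event multiplies $Y(\theta)$ by $1+a$. We write $\sum_{\rm ev}$ for the sum or integral over all possible events, weighted by their rates, and define
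$$D(\theta)=\sum_{\rm ev}\phi(a),\qquad\phi(a)=a-\log(1+a)\ge0.\tag{2.4}$$
Since $\mathcal LY=Y'-mY+\psi Y$ and $\mathcal Lm=V$, we have
$$\mathcal LK=K'+\psi-\theta V-D.\tag{2.5}$$

Fix $r\le T$, and for $0\le t\le r$ let
$$U_t=\log Y_t(r-t)+\int_0^tm_u\,du+\int_0^{r-t}\psi(\theta)\,d\theta.$$
The formula for $\mathcal LY$ shows that $e^{U_t}$ and $U_t+\int_0^tD_u(r-u)\,du$ are local martingales. Also,
$$U_r-U_t=\int_t^r(m_u-m_t)\,du-K_t(r-t)-\int_0^{r-t}\psi(\theta)\,d\theta.\tag{2.6}$$

### 2.3 The empirical distribution of fitness

Assume (1.3) and (1.4). For $\alpha\in[0,1]$, define $\theta_\alpha\in[0,T]$ by $\psi'(\theta_\alpha)=\alpha\sigma^2$. Since $\psi''$ is convex, (1.4) gives $\sup_{[0,T]}\psi''\ll\sigma^3$. Using also (1.2), for fixed $0\le\alpha<\alpha'\le1$ we have
$$\sigma(\theta_{\alpha'}-\theta_\alpha)\to\infty,\qquad\tfrac12(1-\alpha)\sigma^2\theta_\alpha^2\le\Lambda\le\tfrac12\sigma^2T^2.\tag{2.7}$$
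In particular, $\sigma T$, $\Lambda$ and $N\sigma$ all tend to infinity. Implicit constants below may depend on fixed numbers such as $\alpha$.

The proof of Theorem 1.2 has three steps. The first, proved in Section 3, gives the sharp upper bound on the variance and a rough bound on the weights.

**Proposition 2.1.** *We have $v\le(1+o(1))\sigma^2$. For each $\alpha\in(0,1)$, we have $\mathbb E[S_0(\theta_\alpha)]\lesssim\Lambda/\theta_\alpha$.*

Together with (2.3), this shows that
$$\sup_{u\le t}|M_u|=o_p(\sigma^2t)\qquad\text{whenever }1/\sigma\lesssim t\le T.\tag{2.8}$$
Call $\alpha\in[0,1)$ *admissible* if $A_t\ge(\alpha-o_p(1))\sigma^2t$ for every sequence $t$ with $1/\sigma\lesssim t\le T$. Clearly $0$ is admissible. The second step, proved in Section 4, turns a lower bound on the speed into control of the fluctuations.

**Proposition 2.2.** *Suppose $\alpha$ is admissible and $\alpha<\alpha'<(1+\alpha)/2$. Then, for every sequence $r$ with $0\le r\le\theta_{\alpha'}$,*
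$$\int_0^r(m_t-m_0)\,dt=K_0(r)+\int_0^r\psi(\theta)\,d\theta+o_p(1).\tag{2.9}$$

The third step, proved in Section 5, goes in the other direction.

**Proposition 2.3.** *Let $\alpha'\in(0,1)$. If (2.9) holds for every sequence $r$ with $0\le r\le\theta_{\alpha'}$, then $\alpha'$ is admissible.*

*Proof of Theorem 1.2.* By Propositions 2.2 and 2.3, if $\alpha$ is admissible then so is $(1+2\alpha)/3$. Hence every $\alpha<1$ is admissible.

Fix $b>0$. The nonnegative random variable $A_{b/\sigma}/\sigma$ is at least $b-o_p(1)$. Its mean is at most $b+o(1)$ by (2.3) and Proposition 2.1, so it converges in probability to $b$. Because $A$ is monotone, this and (2.8) give (1.5).

Now take $r=b/\sigma$ in (2.9). The left-hand side converges in probability to $b^2/2$, and $\int_0^r\psi\le r^3\sup_{[0,T]}\psi''\to0$. Therefore
$$\int e^{bx}\,\zeta^\sigma(0)(dx)=e^{K_0(b/\sigma)}\to_pe^{b^2/2}.$$
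Every subsequence has a further subsequence along which, on a common probability space, this convergence holds almost surely for all rational $b>0$. The measures have mean zero, so they are tight along this subsequence. By uniform integrability and continuity, every limit has moment generating function $e^{b^2/2}$ on $(0,\infty)$. This identifies the limit as the standard normal distribution.

It follows that $V_0/\sigma^2\ge1-o_p(1)$. Since $\mathbb E[V_0/\sigma^2]\le1+o(1)$, we conclude that $V_0/\sigma^2\to1$ in $L^1$. ∎

## 3 Proof of Proposition 2.1

Sections 3.1 and 3.2 do not use (1.3) or (1.4).

### 3.1 An entropy inequality

Let $\theta>0$ satisfy $\psi''(\theta)<\infty$.

**Lemma 3.1.** *For every configuration, $S$ is nondecreasing in $\theta$, and*
$$D\ge\tfrac14(S-1/N),\qquad\theta D'\ge-2\varepsilon S.$$

*Proof.* We have $\phi(a)\ge a^2/4$ for $-1<a\le1$. Keeping only resampling events gives $D\ge\frac1{8N}\sum_{i,j}(p_i-p_j)^2=\frac14(S-1/N)$.

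Next, $p_k'=p_k(x_k-\sum_jp_jx_j)$. If $G_k$ is a nondecreasing function of $x_k$, then $\sum_kG_kp_k'$ is a covariance of two nondecreasing functions, so it is nonnegative. Taking $G_k=2p_k$ shows that $S'\ge0$.

Split the resampling rate into $(1-\varepsilon)/N$ and an excess, which lies in $[0,2\varepsilon/N]$. Selection and the constant part of resampling contribute $\sum_kG_kp_k'$ to $D'$, where
$$G_k=\frac1N\sum_j\Big[(x_k-x_j)\phi'(|p_k-p_j|)+(1-\varepsilon)\big(\phi'(p_k-p_j)-\phi'(p_j-p_k)\big)\Big].$$
Each summand is nondecreasing in $x_k$, so this contribution is nonnegative. With $z=e^{\theta y}$, mutations of effect $y$ contribute
$$\sum_k(z-1)\phi'(p_k(z-1))\,p_k'+\sum_kp_k\,yz\,\phi'(p_k(z-1)).$$
The first sum is nonnegative by the same covariance argument, because $\phi$ is convex. The second has nonnegative terms.

It remains to treat the excess. Let $\bar p=\exp(\sum_kp_k\log p_k)$, so that $\bar p\le S\le\max_kp_k$ and $\theta p_k'=p_k\log(p_k/\bar p)$. A pair with $d=p_i-p_j\ge0$ contributes to $D$ its excess rate times $-\log(1-d^2)$. The function $p\mapsto p\log(p/\bar p)$ is convex, vanishes at $0$ and $\bar p$, and has minimum $-\bar p/e$. Hence $d'\ge0$ if $p_i\ge\bar p$. Otherwise $p_i\le1/2$ and $\theta d'\ge-S/e$. In both cases $\theta\cdot2dd'/(1-d^2)\ge-p_iS$. Summing over pairs completes the proof. ∎

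Let $R=\theta K'-K=\sum_ip_i\log(Np_i)$. Then $R'=\theta K''$, and $R\le\log(NS)$ by Jensen's inequality. We write $\overline S$, $\overline R$, and so on for expectations at time zero. Applying (2.2) to $K(\theta)$ and using (2.5) and Lemma 3.1, we get
$$\overline S(\theta)-1/N\le4\big(\overline{K'}(\theta)+\psi(\theta)-v\theta\big).\tag{3.1}$$
Applying (2.2) to $K'(\theta)$ and differentiating (2.5) gives $\theta\overline{K''}\ge\theta(v-\psi')-2\varepsilon\overline S$. Integrating, we obtain
$$\int_0^\theta u\,(v-\psi'(u))\,du-2\varepsilon\theta\,\overline S(\theta)\le\overline R(\theta)\le\log\big(N\overline S(\theta)\big).\tag{3.2}$$

### 3.2 Individuals far ahead of the mean

**Lemma 3.2.** *Suppose $z^3\ge128\,\psi''(0)$. Start from any configuration in which at least $k\ge1$ individuals have fitness at least $m_0+z$, and let $t^*=16z^{-1}\log(6N/k)$. Then*
$$\mathbb P\Big(\sup_{t\le t^*}m_t\ge m_0+z/4\Big)\ge\frac{\min\{kz,1\}}{600}.$$

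*Proof.* We may assume $m_0=0$. Let
$$\chi_0(w)=\frac{w_+^2}{1+w^2}=\max_{c\ge0}\big(2cw-c^2(1+w^2)\big).$$
The maximizer $c=w_+/(1+w^2)$ satisfies $c^2\le\chi_0(w)$. Using this value of $c$ at the point $w+y$ gives
$$\chi_0(w+y)\ge\chi_0(w)+y\chi_0'(w)-y^2\chi_0(w).\tag{3.3}$$
Let $\gamma=\min\{z,1/k\}/100$, and define
$$u_i=\gamma e^{-zt/16}\chi_0\big(2X_i(t)/z-1\big),\qquad\Pi_t=\prod_i(1-u_i),\qquad\Sigma=\sum_iu_i.$$
When $i$ replaces $j$, the relative change in $\Pi$ is $-(u_i-u_j)/(1-u_j)$. While $m_t\le z/4$, the contributions to the drift of $\Pi$, divided by $\Pi$, are bounded as follows.

* Selection contributes at most $-\sum_i(x_i-m)u_i\le-z\Sigma/4$, because $u_i=0$ when $x_i\le z/2$.
* Resampling contributes $\sum_{i<j}\frac{\omega_{ij}}N\frac{(u_i-u_j)^2}{(1-u_i)(1-u_j)}\le6\gamma\Sigma\le z\Sigma/16$.
* Mutation contributes at most $8\psi''(0)z^{-2}\Sigma\le z\Sigma/16$, by (3.3).
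* The time derivative contributes at most $z\Sigma/8$.

Thus $\Pi$, stopped when $m$ first reaches $[z/4,\infty)$, is a supermartingale. We have $\Pi_0\le(1-\gamma/2)^k\le1-\gamma k/3$, while $\Pi_{t^*}\ge1-\gamma k/6$ always. If $P$ is the probability in the lemma, then $(1-P)(1-\gamma k/6)\le1-\gamma k/3$. Hence $P\ge\gamma k/6$. ∎

### 3.3 Completion of the proof

Let $\hat\sigma^2=\max\{v,\sigma^2\}$, $\hat\Lambda=\log(N\min\{\hat\sigma,1\})$ and $z_0=\hat\sigma\hat\Lambda^{1/2}$. By (1.3), we have $\hat\Lambda\to\infty$ and $\hat\Lambda\le(1+o(1))\Lambda+\log(\hat\sigma/\sigma)$. By (2.7), for large $N$,
$$\hat\Lambda\le\Lambda+o(\hat\sigma^2T^2)\le\hat\sigma^2T^2.\tag{3.4}$$
Let $Z(z)$ be the number of individuals with fitness at least $m_0+z$ at time zero. Let $z^*=\sup\{z>0:zZ(z)\ge1/32\}$, with $\sup\emptyset=0$. We claim that
$$\mathbb E[z^*]\lesssim z_0.\tag{3.5}$$

For $j\ge0$, let $z_j=2^jz_0$ and $B_j=\{Z(z_j)\ge1/(64z_j)\}$. On $B_j$, apply Lemma 3.2 with $z=z_j$ and $k=\lceil1/(64z_j)\rceil$. Uniformly in $j$, the time in the lemma satisfies $t^*\lesssim(\hat\Lambda+j)/z_j\lesssim T$. Also $(v+\psi''(0))/N\lesssim\hat\sigma^2z_j$. Therefore (2.3) and Markov's inequality give
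$$\mathbb P(B_j)\lesssim\mathbb P\Big(\sup_{t\le t^*}(m_t-m_0)\ge z_j/4\Big)\lesssim\frac{\hat\sigma^2t^*}{z_j}\lesssim(1+j)4^{-j}.$$
Since $z^*\le z_0+\sum_j2z_j\mathbf 1_{B_j}$, the claim follows.

Next we bound $K$ in terms of $z^*$ and $S$. Let $z=(K(\theta)-\log2)/\theta$. The individuals below $m+z$ have total weight at most $e^{\theta z-K(\theta)}=1/2$, so the Cauchy–Schwarz inequality gives $Z(z)\ge1/(4S)$. Thus either $z\le S/8$ or $z\le z^*$. Because $K'=(K+R)/\theta$, we get
$$K'(\theta)\le\frac{R(\theta)+1}\theta+z^*+\frac{S(\theta)}8.\tag{3.6}$$
By (3.2) and the bound $S\le1$, we also have
$$\overline R\le\hat\Lambda+\log_+(\overline S/\hat\sigma)\le\hat\Lambda+\overline S/\hat\sigma.\tag{3.7}$$
Suppose $1/\sigma\ll\theta\le T$, and insert (3.5), (3.6) and (3.7) into (3.1). The terms involving $\overline S$ on the right add up to $(1/2+o(1))\overline S$ and can be moved to the left. Since $1/N\le z_0$ and $\psi(\theta)\le\sigma^2\theta$, we obtain
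$$\overline S(\theta)\lesssim\hat\Lambda/\theta+z_0+(\sigma^2-v)_+\theta.\tag{3.8}$$

Consider those $N$ for which $v\ge\sigma^2$. Then (3.4) and (3.8) give $\overline S(T)\lesssim z_0\le vT$. By (3.2), (3.7) and (3.4),
$$\Lambda+\tfrac12(v-\sigma^2)T^2\le\overline R(T)+o(vT^2)\le\hat\Lambda+O(\log\hat\Lambda)+o(vT^2)\le\Lambda+o(vT^2).$$
This proves that $v\le(1+o(1))\sigma^2$. Consequently $\hat\sigma\sim\sigma$ and $\hat\Lambda\sim\Lambda$. Since $\sigma^2\theta_\alpha^2\lesssim\Lambda$ by (2.7), each term on the right of (3.8) is $O(\Lambda/\theta_\alpha)$ when $\theta=\theta_\alpha$. ∎

## 4 Proof of Proposition 2.2

### 4.1 The effective number of individuals

Let $0<\kappa\le1/2$ and $\tilde\theta=(1+\kappa)\theta$. We measure how many individuals carry the weights $p_i(\theta)$ by
$$n=\Big(\sum_ip_i^{1+\kappa}\Big)^{-1/\kappa}=N\Big(\frac{Y(\theta)^{1+\kappa}}{Y(\tilde\theta)}\Big)^{1/\kappa}.$$
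Jensen's inequality gives $1/n\le S(\theta)\le1$. Define
$$\ell=K'(\tilde\theta),\qquad J=\theta\psi'(\tilde\theta)-\psi(\theta).$$
Roughly, $n$ grows at rate $\ell$ through selection and decreases at rate $J$ through mutation. Since $K$ is convex,
$$\theta\ell\ge\frac{K(\tilde\theta)-K(\theta)}\kappa=K(\theta)+\log(N/n).\tag{4.1}$$

For $n_0\ge24$, define functions on $(0,\infty)$ by
$$g(n)=\begin{cases}1+\kappa-\kappa n/n_0,&n\le n_0,\\(n_0/n)^\kappa,&n\ge n_0,\end{cases}\qquad f(n)=-\frac{ng'(n)}\kappa=\min\Big\{\frac n{n_0},\Big(\frac{n_0}n\Big)^\kappa\Big\}.$$
The function $g$ is continuously differentiable and takes values in $(0,3/2)$. The next lemma is the key estimate. It holds for every configuration, including those in which a single individual carries most of the weight.

**Lemma 4.1.** *If $\theta>0$ and $\tilde\theta\le T$, then*
$$(\mathcal L-\partial_\theta)g(n)\le-\kappa f(n)\Big[\ell-J-\frac{17}{n_0}\big(3+\ell+2\sigma^2\theta\big)\Big]-\frac14D(\theta)\mathbf 1_{\{g(n)\le1/6\}}.$$

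*Proof.* For a given event, let $q^\pm$, $\tilde a$ and $\hat q$ be the values of $p^\pm$, $a$ and $\hat p$ at the parameter $\tilde\theta$. Let $n^+$ be the value of $n$ after the event. We may ignore events with $a=0$. Since $q^\pm=p^\pm(np^\pm)^\kappa$, we have
$$\frac{\tilde a}a\ge(n\hat p)^\kappa,\qquad\Big(\frac n{n^+}\Big)^\kappa=\frac{1+\tilde a}{(1+a)^{1+\kappa}}.\tag{4.2}$$
Regard $g(n)$ as a function of $Y(\theta)$ and $Y(\tilde\theta)$, and separate the linear part of each jump. The formula for $\mathcal LY$ gives
$$(\mathcal L-\partial_\theta)g(n)=-\kappa f(n)\Big[\ell-\frac{\psi(\tilde\theta)-(1+\kappa)\psi(\theta)}\kappa\Big]+\sum_{\rm ev}\mathcal R,\tag{4.3}$$
where
$$\mathcal R=g(n^+)-g(n)+f(n)\big((1+\kappa)a-\tilde a\big).$$
The fraction in (4.3) is at most $J$, because $\psi$ is convex. It remains to bound $\sum_{\rm ev}\mathcal R$.

*A bound for a single event.* The derivative of $g$ with respect to $n^{-\kappa}$ is $n^\kappa f(n)$, which is nondecreasing in $n$. Hence $g$ is a concave function of $n^{-\kappa}$, and for all $n_1>0$,
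$$g(n^+)\le g(n_1)+f(n_1)\big((n_1/n^+)^\kappa-1\big).\tag{4.4}$$
Let $w(a)=1-(1+a)^{-1-\kappa}$. Take $n_1=n$, and use (4.2) and the inequality $(1+a)^{1+\kappa}\ge1+(1+\kappa)a$. This gives
$$\mathcal R\le f(n)\,w(a)\big((1+\kappa)a-\tilde a\big)\le f(n)\,a\,w(a)\big(1+\kappa-(n\hat p)^\kappa\big).\tag{4.5}$$
We will use the following elementary facts. For all $a>-1$, we have $aw(a)\ge a\phi'(a)\ge\phi(a)\ge0$. For $|a|\le1/2$, we have $aw(a)\le4a^2$ and $\phi(a)\le a^2$. For $u>0$, we have $1+\kappa-u^\kappa\le\kappa(1-\log u)\le\kappa/u$. In particular, $\mathcal R\le0$ whenever $n\hat p\ge e$.

*Sums over events.* Let $B=3+\ell+2\sigma^2\theta$. We claim that
$$\sum_{\rm ev}a^2/\hat p\le B,\qquad\sum_{\rm ev}\tilde a^2/\hat q\le B.\tag{4.6}$$
Since $a^2/\hat p\le|a|$, resampling contributes at most $3$ to the first sum, and selection contributes at most $\sum_i(x_i-m)p_i=K'(\theta)\le\ell$. Since $(z-1)^2/\max\{z,1\}\le(z-1)\log z$ for $z>0$, mutation contributes at most $\theta\psi'(\theta)\le\sigma^2\theta$. The same argument at $\tilde\theta$ bounds the second sum.

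*The case $n\le n_0/4$.* If $a>3$, then $n\hat p>3$, so $\mathcal R\le0$. If $a\le3$, apply (4.4) with $n_1=(1+a)n$, which is at most $n_0$. This gives
$$g(n^+)-g(n)\le\frac n{n_0}\big(-\kappa a+\tilde a-a\big),$$
which says that $\mathcal R\le0$. Since $g(n)\ge1$, the lemma holds in this case.

*The case $n>n_0/4$.* Now $n>6$. If $n\hat p<e$, then $|a|\le\hat p<1/2$. Hence (4.5) shows that every event satisfies
$$\mathcal R\le\frac{16\kappa f(n)}{n_0}\cdot\frac{a^2}{\hat p}.\tag{4.7}$$
With (4.6), this proves the lemma when $g(n)>1/6$.

Finally, suppose $g(n)\le1/6$, so that $f(n)=g(n)=(n_0/n)^\kappa$. For an event with $(n_0\hat p)^\kappa\ge1/2$, inequality (4.5) gives
$$\mathcal R\le aw(a)\big((1+\kappa)g(n)-(n_0\hat p)^\kappa\big)\le-\tfrac14\phi(a).$$
For any other event, $|a|\le1/2$ and $(n_0\hat p)^{1-\kappa}\le2^{1-1/\kappa}\le2\kappa$. By (4.2),
$$\phi(a)\le a^2\le\frac{\tilde a^2}{\hat q}\cdot\frac{\hat p}{(n\hat p)^\kappa}=\frac{\tilde a^2}{\hat q}\cdot\frac{f(n)}{n_0}(n_0\hat p)^{1-\kappa}\le\frac{2\kappa f(n)}{n_0}\cdot\frac{\tilde a^2}{\hat q}.$$
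Combining the last two displays with (4.6) and (4.7), we get $\sum_{\rm ev}(\mathcal R+\phi(a)/4)\le17\kappa f(n)B/n_0$, as required. ∎

### 4.2 Control of the fluctuations

Fix $\alpha_1$ and $\alpha_2$ with $\alpha'<\alpha_1<\alpha_2<(1+\alpha)/2$. Let $\beta=2\alpha_2-\alpha\in(0,1)$ and $\eta=(1-\beta)/4$. Set
$$r=\theta_{\alpha_1},\qquad h=r-\theta_{\alpha'},\qquad\kappa=\min\Big\{\frac12,\frac{\theta_{\alpha_2}}r-1\Big\},\qquad\lambda=\frac\Lambda r.$$
By (2.7),
$$\lambda\gtrsim\sigma^2r\gg\sigma,\qquad\kappa\Lambda\ge\kappa\lambda h\gtrsim(\sigma\kappa r)(\sigma h)\to\infty.\tag{4.8}$$
Let $n_0=C_0\max\{1,1/\lambda\}$, where $C_0\ge24$ is a constant chosen below. By (1.3), we have $\log(N/n_0)\ge(1-\eta)\Lambda$ for large $N$. At time $t\in[0,r]$, we evaluate all quantities at $\theta=r-t$, and we write $n_t$ and $G_t=g(n_t)$ accordingly.

*Step 1: a lower bound for $K$.* Let $\varsigma$ be the first time $t\le r$ at which
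$$K_t(\theta)\le\frac{\alpha\sigma^2\theta^2}2-\int_0^\theta\psi(u)\,du-\eta\Lambda,$$
with $\varsigma=\infty$ if there is no such time. We show that $\mathbb P(\varsigma\le r)\to0$.

Divide $[0,r]$ into a large fixed number of equal intervals, and apply the admissibility of $\alpha$ to each of them, using (2.1). Since $A$ is nondecreasing and (2.8) holds, we obtain
$$\sup_{0\le t\le u\le r}\big(\alpha\sigma^2(u-t)-(m_u-m_t)\big)=o_p(\sigma^2r).$$
Recall that $\sigma^2r^2\lesssim\Lambda$. By (2.6), on $\{\varsigma\le r\}$ we therefore have $U_r-U_\varsigma\ge(\eta-o_p(1))\Lambda$. On the other hand, $e^U$ is a positive supermartingale, so
$$\mathbb P(\varsigma\le r,\ U_r-U_\varsigma\ge\eta\Lambda/2)\le e^{-\eta\Lambda/2}.$$
Hence $\mathbb P(\varsigma\le r)\to0$.

*Step 2: the drift of $G$.* Since $\tilde\theta\le\theta_{\alpha_2}$, we have $0\le J\le\alpha_2\sigma^2\theta-\psi(\theta)$. For $t<\min\{\varsigma,r\}$, inequality (4.1) and an integration by parts give
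$$\theta(\ell-J)\ge\log\frac Nn-\eta\Lambda-\int_0^\theta u\big(\beta\sigma^2-\psi'(u)\big)\,du\ge\log\frac Nn-(\eta+\beta)\Lambda.$$
If $n\le n_0e^{\eta\Lambda}$, the right-hand side is at least $\eta\Lambda$, so $\ell-J\ge\eta\lambda$.

The expression in square brackets in Lemma 4.1 equals
$$\Big(1-\frac{17}{n_0}\Big)(\ell-J)-\frac{17}{n_0}\big(3+J+2\sigma^2\theta\big).$$
Here $J+2\sigma^2\theta\le3\sigma^2r\lesssim\lambda$ and $1/n_0=\min\{1,\lambda\}/C_0$. We can therefore fix $C_0$ so that this expression is at least $\eta\lambda/2$ whenever $n\le n_0e^{\eta\Lambda}$. For larger $n$, it is at least $-C\lambda$ for a constant $C$, and $f(n)\le e^{-\eta\kappa\Lambda}$. By Lemma 4.1, there is a deterministic $\delta\lesssim\kappa\Lambda e^{-\eta\kappa\Lambda}$ such that
$$G_{t\wedge\varsigma}+\int_0^{t\wedge\varsigma}\Big(\frac{\eta\kappa\lambda}2f(n_u)+\frac14D_u(r-u)\mathbf 1_{\{G_u\le1/6\}}-\frac\delta r\Big)du\tag{4.9}$$
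is a local supermartingale on $[0,r]$. It is bounded below, so it is a supermartingale. By (4.8), $\delta\to0$.

*Step 3: $G$ becomes small by time $h$.* Since $G_0\le3/2$, it follows from (4.9) and (4.8) that
$$\mathbb E\int_0^{h\wedge\varsigma}f(n_u)\,du\lesssim\frac1{\kappa\lambda}\ll h.$$
Hence there is a deterministic $t_0\in[0,h]$ such that $f(n_{t_0})\to_p0$. The function $f$ is small both when $n/n_0$ is very large and when it is very small. The second possibility is excluded by Proposition 2.1, which together with (2.1) and the monotonicity of $S$ gives
$$\mathbb E[n_0/n_{t_0}]\le n_0\,\mathbb E[S_{t_0}(r)]\lesssim n_0\min\{1,\lambda\}=C_0.$$
Thus $\mathbb P(n_{t_0}\le n_0)\to0$. Therefore $G_{t_0}\to_p0$, and so $\mathbb E[G_{t_0}]\to0$.

*Step 4: $G$ stays small.* Apply optional stopping to (4.9) from time $t_0$ onward. Because $\mathbb E[G_{t_0}]+\delta\to0$ and $\mathbb P(\varsigma\le r)\to0$, we get
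$$\mathbb P\Big(\sup_{t_0\le t\le r}G_t>1/6\Big)\to0,\qquad\int_{t_0}^rD_u(r-u)\mathbf 1_{\{G_u\le1/6\}}\,du\to_p0.$$
Hence $\int_h^rD_u(r-u)\,du\to_p0$.

Now let $0\le r'\le\theta_{\alpha'}$. Shifting time by $r-r'\ge h$ and using (2.1), we find that $I_{r'}\to_p0$, where $I_t=\int_0^tD_u(r'-u)\,du$. Define $U$ with $r'$ in place of $r$, and let $W_t=U_t-U_0$. By Section 2.2, $e^{W_t}-1-W_t-I_t$ is a local martingale. Given $c>0$, let $\varrho$ be the minimum of $r'$ and the first time at which $I$ reaches $c$. Fatou's lemma gives $\mathbb E[e^{W_\varrho}-1-W_\varrho]\le c$, while $\mathbb P(\varrho<r')\to0$. Since $c$ is arbitrary, $W_{r'}\to_p0$. By (2.6), this is (2.9). ∎

## 5 Proof of Proposition 2.3

Fix $b>0$, and let $u=b/\sigma$ and $r=\theta_{\alpha'}-2u$. Take the second difference of (2.9) at the points $r$, $r+u$ and $r+2u$. Since $K_0$ is convex and $\psi'$ is increasing, we get
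$$\int_r^{r+u}(m_{t+u}-m_t)\,dt\ge u^2\psi'(r)-o_p(1)=\alpha'b^2-o_p(1),$$
where the last step uses $\sup_{[0,T]}\psi''\ll\sigma^3$.

Let $H_j=\int_{ju}^{(j+1)u}(A_{t+u}-A_t)\,dt$. By (2.1) and (2.8), we have $H_0\ge\alpha'b^2-o_p(1)$. Since $H_0\ge0$, it follows that $\mathbb E[(\alpha'b^2-H_0)_+]\to0$. By (2.1), the same holds for $H_j$, uniformly over $j$ with $ju\le T$.

Suppose $1/\sigma\lesssim t\le T$. Take $b$ small enough that $t\ge2u$, and let $k=\lfloor t/u\rfloor-1$. The sum $H_0+\dots+H_{k-1}$ telescopes and is at most $uA_t$. Hence $\mathbb E[(k\alpha'b^2-uA_t)_+]=o(k)$, which gives
$$\frac{A_t}{\sigma^2t}\ge\alpha'\Big(1-\frac{2b}{\sigma t}\Big)-o_p(1).$$
Since $b$ can be taken arbitrarily small, $\alpha'$ is admissible. ∎

## 6 Proof of Theorem 1.1

In this section $\varepsilon=0$ and the population is in equilibrium.

### 6.1 Sufficiency

Assume (1.1). We verify (1.3) and (1.4), without using that $\xi$ is integer-valued.

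We have $\psi''(\theta)=\mu s^2H(s\theta)$, where $H(u)=\mathbb E[\xi^2e^{u\xi}]$. The derivative of $\log H$ is bounded and has a positive limit at infinity. Hence there are constants $c,C>0$ such that
$$e^{-C(u-w)}\le H(w)/H(u)\le Ce^{-c(u-w)},\qquad0\le w\le u.\tag{6.1}$$
Choose $T$ so that $\Lambda=\frac13\log(N^3\mu s^2)$, which tends to infinity. Let $u=sT$ and $h=\min\{T,1/s\}$. By (1.2) and (6.1),
$$\psi''(0)\lesssim\psi''(T)\asymp\sigma^2/h,\qquad\Lambda\asymp\sigma^2T^2.\tag{6.2}$$
If $u\ge1$, then $\Lambda\gtrsim(\mu/s)e^{cu}$. Therefore (1.1) gives
$$\max\{1,u\}\lesssim\log\Lambda+\log(2+s/\mu)\ll\sqrt\Lambda.$$
It follows that $\sigma h\asymp\sqrt\Lambda/\max\{1,u\}\to\infty$, which by (6.2) implies (1.4).

Next, $\sigma^3/(\mu s^2)\asymp\sigma hH(u)$, and the logarithm of this quantity is $O(\log\Lambda+u)=o(\Lambda)$. Since $\mu s^2\le1$, we get $\log\min\{\sigma,1\}=\frac13\log(\mu s^2)+o(\Lambda)$, which is (1.3). Theorem 1.2 now shows that the wave is asymptotically Gaussian.

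### 6.2 Necessity

Suppose the wave is asymptotically Gaussian with scale $d=d_N$, and write $\zeta=\zeta^d(0)$.

**Lemma 6.1.** *We have $v/s^2\to\infty$ and $N^2v\to\infty$.*

*Proof.* The measure $\zeta$ is supported on a translate of $(s/d)\mathbb Z$, so $d/s\to\infty$. Fatou's lemma gives $\liminf v/d^2\ge1$. This proves the first claim.

Suppose that $N^2v$ is bounded along a subsequence, and pass to this subsequence. Fix $u\in\mathbb R$, and let
$$\varphi=\int e^{\mathrm iux}\,\zeta(dx),\qquad Q=|\varphi|^2,\qquad\Theta(u)=\int\big(1-\cos(uy/d)\big)\,\nu(dy).$$
Computing the effects of resampling, mutation and selection in turn, we get
$$\mathcal LQ=\frac2N(1-Q)-2\Theta(u)\Big(Q-\frac1N\Big)+2d\,\mathrm{Re}\Big(\bar\varphi\int xe^{\mathrm iux}\,\zeta(dx)\Big)+O\Big(\frac{\sqrt V}N\Big),\tag{6.3}$$
where $\bar\varphi$ is the complex conjugate.

We claim that the third term has expectation $o(\sqrt v)$. Let $\chi:\mathbb R\to[0,1]$ be even, continuous, compactly supported, and equal to $1$ on $[-L,L]$. Then $\int x\chi(x)e^{\mathrm iux}\zeta(dx)$ converges in probability to a purely imaginary number, while $\varphi$ converges to a real number. By bounded convergence, this part of the term has expectation $o(d)=o(\sqrt v)$. By the Cauchy–Schwarz inequality, the expectation of the remaining part is at most $2(v\,\mathbb E[\zeta(\{|x|>L\})])^{1/2}$ in absolute value. Since $L$ is arbitrary, the claim follows.

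Now $\mathbb E[\mathcal LQ]=0$, $\mathbb E[Q]\to e^{-u^2}$ and $\sqrt v\lesssim1/N$. Thus (6.3) implies that $N\Theta(u)\to e^{u^2}-1$ for every $u$. However, $1-\cos2x\le4(1-\cos x)$, so $\Theta(2)\le4\Theta(1)$. This gives $e^4-1\le4(e-1)$, which is false. ∎

We now combine Lemma 6.1 with an upper bound on $v$. Choose $\theta$ with $\psi'(\theta)=v/2$, so that $\psi(\theta)\le v\theta$. Since $K'=\sum_i(p_i-1/N)(x_i-m)$, the Cauchy–Schwarz inequality and (3.1) give
$$\overline S-1/N\le4\big(Nv(\overline S-1/N)\big)^{1/2}.$$
Hence $N\overline S\le1+16N^2v$, and (3.2) gives $v\theta^2/4\le\log(1+16N^2v)$. Because $\xi$ is bounded, $\psi'(\theta)\le C\mu s(e^{Cs\theta}-1)$, and so $s\theta\gtrsim\log(1+v/(\mu s))$.

Write $k=v/s^2$, $\rho=s/\mu$ and $w=k^{3/2}\rho$. By Lemma 6.1, $k\to\infty$ and
$$I:=k\log^2(1+k\rho)\lesssim\log(N^2v)=\tfrac23\big(\log(N^3\mu s^2)+\log w\big).\tag{6.4}$$
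It suffices to prove (1.1) along subsequences of the following three kinds.

* If $w$ is bounded, then $\rho\to0$ and $N^3\mu s^2=(N^2v)^{3/2}/w\to\infty$. Thus (1.1) holds.
* If $w\to\infty$ and $k\rho\le1$, then $\rho\to0$ and $I\asymp w^2\gg\log w$. By (6.4), $\log(N^3\mu s^2)\gtrsim I\to\infty$.
* If $k\rho\ge1$, then $\log w\le\log k+\log(1+k\rho)\ll I$. By (6.4), $\log(N^3\mu s^2)\gtrsim I\gtrsim k\log^2(2+\rho)$.

This completes the proof of Theorem 1.1. ∎

## 7 Proof of Corollary 1.3

By Section 6.1, conditions (1.3) and (1.4) hold. Since $\sigma T\to\infty$ and $\sigma^2T\to0$, we have $\sigma\to0$ and $T\to\infty$. Then (1.3) and (2.7) give $\log N\lesssim\sigma^2T^2+\log T\ll T$. We can therefore choose $\varepsilon\to0$ so slowly that
$$\varepsilon^2\gg\sigma^2t_N,\qquad\varepsilon t_N\gg\log N.$$
In particular, $\varepsilon\gg\sigma$.

Let $\omega_{ij}$ be the point of $[1-\varepsilon,1+\varepsilon]$ nearest to $1+\min\{x_i,x_j\}-m$. Theorem 1.2 has been proved for the process with these resampling rates. As long as $\max_i|x_i-m|\le\varepsilon$, the total rate at which $i$ replaces $j$ is $(1+x_i-m)/N$, exactly as in the model of Section 1.5. It therefore suffices to show that this process, started with all fitnesses equal to zero, satisfies $\max_i|X_i(t)-m_t|\le\varepsilon$ for all $t\le t_N$ with probability tending to one.

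Proposition 2.1, which bounds the expected variance at an exponential time with mean $t_N$, gives $\int_0^{2t_N}\mathbb E[V_t]\,dt\lesssim\sigma^2t_N$. Arguing as for (2.3), we obtain
$$\mathbb P\Big(\sup_{t\le2t_N}|m_t|\ge\varepsilon/8\Big)\lesssim\frac{\sigma^2t_N}\varepsilon+\frac{\sigma^3t_N}{\varepsilon^2}\ll\varepsilon.\tag{7.1}$$

Suppose that some individual is at least $\varepsilon$ above the mean before time $t_N$. Apply Lemma 3.2 at the first such time, with $k=1$ and $z=\varepsilon$. With conditional probability at least $\varepsilon/600$, the mean increases by $\varepsilon/4$ within a further time $16\varepsilon^{-1}\log(6N)\le t_N$. By (7.1), the probability that such an individual appears tends to zero.

For the other direction, let $\theta>0$. Selection events decrease $\sum_ie^{-\theta X_i}$, so $e^{-t\psi(-\theta)}\sum_ie^{-\theta X_i(t)}$ is a supermartingale. Also $\psi(-\theta)\le\mu s^2\theta^2/2\le\sigma^2\theta^2/(2T)$. Taking $\theta=\varepsilon T/(2\sigma^2t_N)$, the maximal inequality gives
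$$\mathbb P\Big(\inf_{t\le t_N}\min_iX_i(t)\le-\varepsilon/2\Big)\le N\exp\Big(-\frac{\varepsilon^2T}{8\sigma^2t_N}\Big)\to0.$$
Together with (7.1), this shows that with probability tending to one, no individual falls $\varepsilon$ below the mean before time $t_N$. ∎
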